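\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\oin}{\omega_{\mathrm{in}}}
\newcommand{\oout}{\omega_{\mathrm{out}}}

\begin{document}

\title{\textbf{Recurrence and diffusive bounds\\ for the random wind-tree model}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the billiard in the complement of a Poisson family of axis-parallel boxes in $\R^d$, which are allowed to overlap. For $d=2$ this is the wind-tree model of the Ehrenfests, with independently placed trees. We prove that the planar system is almost surely recurrent, for every density and every direction of motion. In every dimension, we prove that the displacement at time $t$ is at most of order $\sqrt t$ in probability. The proofs require neither hyperbolicity nor a small parameter.
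\end{abstract}

\section{Introduction}
\label{sec-intro}

A wind-tree model is a Lorentz gas whose scatterers, the \emph{trees}, are boxes with sides parallel to the coordinate axes. A point particle moves among the trees at unit speed and is reflected elastically by them. Each reflection changes the sign of one component of the velocity, so an orbit uses only finitely many velocities.

The basic example is planar, and was introduced by P.~and T.~Ehrenfest in 1912 \cite{ee}. Congruent squares are scattered at random, and the particle moves parallel to their diagonals. We take the squares to be independent, that is, centered at the points of a Poisson process, so they may overlap. This is one of the two versions analyzed by Hauge and Cohen \cite{hc}. At low density the complement of the trees has an unbounded component, and the geometry leaves the particle free to escape.

As a dynamical system, the model is a polygonal billiard with an infinite invariant measure. Poincar\'e's theorem does not apply, and the first question about the long-time behavior is whether typical orbits come back. The second is how fast they spread. The Lyapunov exponents vanish, so the theory of dispersing billiards is of no help with either.

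\medskip

Both questions have been answered for a periodic array of rectangles in the plane. There the flow is recurrent in almost every direction \cite{hlt,ah}, although it may have divergent directions \cite{de}. It is also superdiffusive, with displacement exponent $2/3$ \cite{dhl}. These results rest on the renormalization of a compact translation surface, which a random table does not possess. For non-periodic tables, recurrence is known for configurations that are generic in the sense of Baire \cite{tr,mt}. This gives no information on a random sample. The difficulty of passing from topological to probabilistic typicality in the plane is discussed in \cite{le,lt}.

For random trees, the rigorous results concern limits of vanishing density. Gallavotti derived the kinetic equation \cite{ga}, and Lutsko and T\'oth proved an invariance principle in three dimensions, with the time scale tied to the density \cite{lut}. (See \cite{lm} for recent work on the periodic low-density limit.) At fixed density, the kinetic computations of \cite{hc} and the simulations of \cite{wl} predict that the overlapping model spreads more slowly than a Brownian motion. To our knowledge, neither recurrence nor any nontrivial bound on the displacement has been proved for it.

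\medskip

This note shows that the planar model is almost surely recurrent at every density and in every direction, and that in every dimension the motion is at most diffusive. The same holds for the periodic model once small random trees are added, at any positive density. Thus the exponent $2/3$ does not survive such a perturbation.

Recurrence was proved for random Lorentz tubes by Seri, Lenci, Degli Esposti and Cristadoro \cite{sldc}; see also \cite{cls}. Their argument has three parts. The table is cut by transparent walls, which carry the same invariant measure for all realizations of the scatterers. Almost any two points of a wall are shown to be connected, by a chain of stable and unstable manifolds. Time reversal then yields recurrence, through the system seen from the particle and Atkinson's theorem \cite{at}.

Our argument also uses transparent walls and time reversal. Two nearby parallel line elements on a wall will be connected by the randomness of the trees that lie beyond the wall. Overlapping trees form re-entrant corners, and a suitably placed corner sends the first line element back along the second. If both have come from a given source, time reversal shows that the orbit returns to the source. Every layer of trees therefore turns back a part of the outgoing current that is \emph{quadratic} in that current. This is quantitative enough to work in the plane as well as in a tube.

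Several ingredients have classical origins. The role of re-entrant corners was identified by Hauge and Cohen. Adding one layer at a time to obtain a quadratic relation is the method of invariant imbedding in transport theory \cite{bw}. The resulting estimate has the form of the Nash-Williams inequality for electrical networks \cite{nw}. Crossing probabilities of slabs are also central to the study of Fick's law in mirror models \cite{cl}.

Section \ref{sec-pre} defines the model and states the results. Section \ref{sec-scheme} derives them from a single inequality, which is proved in Section \ref{sec-detail}. The Appendix lists some examples and treats an ensemble of disjoint trees.

\section{Precise statement of the results}
\label{sec-pre}

Let $d\ge2$. For $a\in\R^d$ and $s\in[0,\infty)^d$, the \emph{box} with corner $a$ and sides $s$ is
\[
  B(a,s):=\prod_{i=1}^d\,[a_i,a_i+s_i].
\]
Its \emph{lower $j$-face} is its intersection with the hyperplane $\{q_j=a_j\}$. A box with one vanishing side is a two-sided mirror.

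The trees consist of a random family of boxes $\om$, with law $\Pi$, and a fixed family $\B$, which may be empty. The \emph{table} $Q_\om$ is the complement of their union. Given a unit vector $\theta$, set $\V:=\{(\pm\theta_1,\dots,\pm\theta_d)\}$. The \emph{billiard flow} $\phi^t$ acts on $Q_\om\times\V$ as follows. The particle moves freely until it meets a face orthogonal to the $j$-th axis, and then $v_j$ changes sign. We write $(q_t,v_t):=\phi^t(q,v)$ and call the pairs $(q,v)$ \emph{line elements}.

Our assumptions are these:

\begin{itemize}
\item[(A1)] The parameters $(a,s)$ of the boxes of $\om$ form a Poisson process on $\R^d\times[0,1]^d$ with intensity $\rho\,da\,\nu(ds)$. Here $\rho>0$, and $\nu$ is a probability measure such that, for every $j$,
\[
  \nu\{s_i>0\text{ for all }i\ne j\}>0 .
\]

\item[(A2)] The family $\B$ is locally finite and $L\Z^d$-periodic, for some $L\ge1$. No box of $\B$ meets any of the \emph{corridors}
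\[
  \{q:\ \mathrm{dist}(q_i,L\Z)\le3\},\qquad i=1,\dots,d .
\]

\item[(A3)] $\theta_*:=\min_i\theta_i>0$.
\end{itemize}

The main case is $\B=\emptyset$, where (A2) holds with $L=1$. Assumption (A3) only excludes motion in a lower-dimensional coordinate subspace. The letters $C$ and $\kappa$, with or without indices, denote positive constants that depend only on the data in (A1)--(A3). Expectation with respect to $\Pi$ is written $\E$.

The orbits that hit an edge, or two faces at once, form a null set and are discarded. Collisions cannot accumulate in finite time. Indeed, between two sign changes of $v_j$ the coordinate $q_j$ passes from the level of one face to a different such level, and a bounded region contains finitely many faces. The flow preserves the product $m$ of Lebesgue measure on $Q_\om$ and counting measure on $\V$.

We call the flow \emph{recurrent} if, for every measurable set $A$, almost every point of $A$ returns to $A$ at arbitrarily large times.

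\begin{theorem}
\label{thm-rec}
Let $d=2$ and assume \emph{(A1)--(A3)}. For $\Pi$-a.e.\ $\om$, the flow $(Q_\om\times\V,\phi^t,m)$ is recurrent.
\end{theorem}

To measure the displacement we take the point of view of the particle, as in \cite{le,sldc}. Let
\[
  \Sigma:=\{(\om,q,v):\ q\in Q_\om\cap[0,L)^d,\ v\in\V\},
\]
and let $\lambda$ be the probability measure on $\Sigma$ proportional to $\Pi(d\om)\,m(dq\,dv)$. This is the equilibrium state of a particle together with its surroundings, taken modulo $L\Z^d$.

\begin{theorem}
\label{thm-diff}
Let $d\ge2$ and assume \emph{(A1)--(A3)}. For all $t\ge1$ and $r>0$,
\[
  \lambda\Big(\max_{0\le u\le t}|q_u-q_0|\ge r\Big)\le\frac{C\,t}{r^2}.
\]
\end{theorem}

The two theorems have the following consequences.

\begin{corollary}
\label{cor}
Assume \emph{(A1)--(A3)}.
\begin{itemize}
\item[(a)] For $\Pi$-a.e.\ $\om$, $m$-a.e.\ initial condition and every $\eta>0$,
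\[
  |q_t-q_0|=O\big(t^{1/2}(\log t)^{1/2+\eta}\big)\qquad(t\to\infty).
\]
\item[(b)] For every $0<p<2$, $\ \sup_{t\ge1}t^{-p/2}\int|q_t-q_0|^p\,d\lambda<\infty$.
\item[(c)] If $d=2$, then for $\Pi$-a.e.\ $\om$ the full billiard flow on $Q_\om\times S^1$ is recurrent for the Liouville measure.
\end{itemize}
\end{corollary}

\begin{remark}
The method needs re-entrant corners. It does not cover disjoint convex trees, although it covers some disjoint non-convex ones (see the Appendix). Theorem \ref{thm-diff} is only an upper bound: we do not prove the strict subdiffusivity predicted in \cite{hc}. We make no claim about ergodicity.
\end{remark}

\section{Scheme of the proofs}
\label{sec-scheme}

A \emph{transparent wall} is a piece of a hyperplane $\{q_i=\mathrm{const}\}$ that contains no face of a tree. We use countably many fixed hyperplanes, all of which almost surely have this property. The line elements based on such a wall carry the flux measure
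\[
  d\mu:=|v_i|\,dq,
\]
where $dq$ is the $(d-1)$-dimensional volume. We use three standard facts \cite[Ch.~6]{cfs}. They are elementary here, since the flow is piecewise a translation.

\begin{itemize}
\item[(F1)] A one-to-one map between sets of line elements on walls, obtained by following the flow, preserves $\mu$.
\item[(F2)] Let $E$ be a set of line elements on walls and $T$ a time interval. Then $m\{\phi^ux:\ x\in E,\ u\in T\}\le|T|\,\mu(E)$, with equality if $(x,u)\mapsto\phi^ux$ is one-to-one on $E\times T$.
\item[(F3)] The involution $I(q,v):=(q,-v)$ satisfies $I\phi^tI=\phi^{-t}$.
\end{itemize}

For an integer $n\ge1$, let $D_n:=[-nL,nL]^d$. For $1\le h<n$, let $E(h,n)$ be the set of outgoing line elements on $\partial D_h$ whose orbit reaches $\partial D_n$ before it returns to $D_h$. Define
\[
  J(h,n):=\mu(E(h,n)).
\]
This is the steady current that flows when $D_h$ is a reservoir of unit density and particles are absorbed on $\partial D_n$. It depends on $\om$, is non-increasing in $n$, and satisfies $J(h,n)\le Ch^{d-1}$.

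Everything follows from the next estimate, which is proved in Section \ref{sec-detail}.

\begin{proposition}
\label{prop-layer}
There exist an integer $\ell\ge1$ and a constant $\kappa>0$ such that, for all $1\le h<k$,
\[
  \E J(h,k)-\E J(h,k+\ell)\ \ge\ \kappa\,\frac{\big(\E J(h,k)\big)^2}{k^{d-1}}.
\]
\end{proposition}

The first step is to sum over the layers. The result says that the mean current exceeds the one prescribed by Fick's law by at most a constant factor.

\begin{theorem}
\label{thm-fick}
For all $1\le h<n$,
\[
  \E J(h,n)\le C\Big(\sum_{k=h}^nk^{1-d}\Big)^{-1}.
\]
\end{theorem}

\begin{proof}
Write $f_k:=\E J(h,k)$. We may assume $f_n>0$. For $h<k\le n-\ell$, monotonicity and Proposition \ref{prop-layer} give
\[
  \frac1{f_{k+\ell}}-\frac1{f_k}\ \ge\ \frac{f_k-f_{k+\ell}}{f_k^2}\ \ge\ \kappa\,k^{1-d}.
\]
The sum of the left-hand sides over these $k$ telescopes, and is at most $\ell/f_n$. There remain at most $\ell+1$ values of $k$ in $[h,n]$. Each of them satisfies $k^{1-d}\le h^{1-d}\le C/f_n$.
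\end{proof}

The second step turns the decay of the current into recurrence.

\begin{proof}[Proof of Theorem \ref{thm-rec}]
For $d=2$ the series in Theorem \ref{thm-fick} diverges. Since $J(h,n)$ is monotone in $n$, for $\Pi$-a.e.\ $\om$ we have $J(h,n)\to0$ as $n\to\infty$, for every $h$. Fix such an $\om$.

Let $N_h$ be the set of outgoing line elements on $\partial D_h$ whose orbit never returns to $D_h$. Those with an unbounded forward orbit belong to every $E(h,n)$, so they form a $\mu$-null set. Now consider those whose forward orbit stays in a given $D_n$. The map $(x,u)\mapsto\phi^ux$ is one-to-one on $N_h\times(0,\infty)$, and $D_n$ has finite volume. By (F2), they too form a null set. Hence $\mu(N_h)=0$.

An orbit that has a last visit to $D_h$ passes through $N_h$. By (F2), almost every orbit starting in $D_h$ therefore visits $D_h$ at arbitrarily large times. The speed is $1$ and $L\ge1$, so such an orbit lies in $D_{h+1}$ at infinitely many positive integer times.

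Let $W\subset D_h\times\V$ be a wandering set for $\phi^1$, that is, a set whose images $\phi^nW$ are pairwise disjoint. Then
\[
  \sum_{n\ge0}m\{x\in W:\ \phi^nx\in D_{h+1}\times\V\}
  =\sum_{n\ge0}m\big(\phi^nW\cap(D_{h+1}\times\V)\big)<\infty .
\]
So almost every point of $W$ visits $D_{h+1}$ at only finitely many positive integer times, and $m(W)=0$. As $h$ is arbitrary, $\phi^1$ has no wandering set of positive measure. By Halmos' recurrence theorem \cite[\S1.1]{aa}, this means that almost every point of any measurable set returns to it infinitely often.
\end{proof}

The third step passes to the system seen from the particle.

\begin{proof}[Proof of Theorem \ref{thm-diff}]
For $h\ge1$, let $G$ be the event
\[
  \max_{0\le u\le t}|q_u-q_0|_\infty>3hL .
\]
An orbit that starts in $D_h$ and satisfies $G$ reaches $\partial D_{2h}$ before time $t$. At its last visit to $D_h$ before it first does so, it lies in $E(h,2h)$. By (F2),
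\[
  m\big(G\cap(D_h\times\V)\big)\le t\,J(h,2h).
\]
The cube $D_h$ consists of $(2h)^d$ translates of the period cell, and the law of the table is invariant under $L\Z^d$. Hence the expectation of the left-hand side is $Z(2h)^d\lambda(G)$, where $Z>0$ is the normalizing constant of $\lambda$. Theorem \ref{thm-fick} gives $\E J(h,2h)\le Ch^{d-2}$. Therefore
\[
  \lambda(G)\le Ct/h^2 .
\]
For $r\ge4L\sqrt d$, take $h=\lfloor r/(4L\sqrt d)\rfloor$. For smaller $r$ the assertion holds after enlarging $C$, because $t\ge1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (a), apply Theorem \ref{thm-diff} with $t=2^n$ and $r=2^{n/2}n^{1/2+\eta}$. The Borel--Cantelli lemma gives the claim $\lambda$-almost everywhere, and translation invariance extends it to all cells. For (b), integrate the tail bound. For (c), Theorem \ref{thm-rec} and Fubini's theorem show that, for a.e.\ $\om$, the flow is recurrent in almost every direction. A wandering set for the full flow then has a null section in almost every direction, so it is null.
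\end{proof}

\section{The backscattering estimate}
\label{sec-detail}

It remains to prove Proposition \ref{prop-layer}. We begin with two elementary lemmas. The first describes the action of a corner.

\begin{lemma}
\label{lem-corner}
Let $H$ be a hyperplane orthogonal to the $d$-th axis. Let $p,y\in H$ with $|y-p|_\infty\le\eps$, and let $c:=p+\tau\theta$ with $\tau>\eps/\theta_*$. Consider the billiard orbit of $(y,\theta)$ in the orthant
\[
  O_c:=\{q:\ q_j\le c_j\text{ for all }j\}.
\]
It hits each wall of $O_c$ once, at a point within $\ell^\infty$-distance $2\eps/\theta_*$ of $c$. It returns to $H$ at time $2\tau$, as the line element $(2p-y,-\theta)$.
\end{lemma}

\begin{proof}
In an orthant the coordinates evolve independently. At time $u$ the $j$-th coordinate equals $c_j-\theta_j|u-t_j|$, where
\[
  t_j:=\tau-\frac{y_j-p_j}{\theta_j}\in(0,2\tau),\qquad t_d=\tau .
\]
At time $t_j$, the $i$-th coordinate differs from $c_i$ by at most $|t_i-t_j|\le2\eps/\theta_*$. At time $2\tau$ all the reflections have taken place, and the $j$-th coordinate is $c_j-\theta_j(2\tau-t_j)=2p_j-y_j$.
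\end{proof}

The second lemma is the source of the quadratic term. Here $|\cdot|$ denotes the $(d-1)$-dimensional volume.

\begin{lemma}
\label{lem-mid}
If $S\subset\R^{d-1}$ is convex and $Y\subset S$ is measurable, then
\[
  \int_S\big|\{y\in Y:\ 2p-y\in Y\}\big|\,dp=2^{1-d}\,|Y|^2 .
\]
\end{lemma}

\begin{proof}
For fixed $y\in Y$, the points $p$ with $2p-y\in Y$ form the set $(y+Y)/2$. This set lies in $S$ and has volume $2^{1-d}|Y|$. Integrate over $y$.
\end{proof}

We now fix the constants. By (A1) there is $\delta\in(0,1/3]$ such that
\[
  \nu_j:=\nu\{s_i\ge3\delta\text{ for all }i\ne j\}>0\qquad\text{for every }j .
\]
Set $\eps:=\delta\theta_*/2$ and $K:=5/\theta_*$, and choose an integer $\ell>6/\theta_*$.

Fix $1\le h<k$ and write $R:=kL$. Let $\oin$ be the family of random boxes that meet $D_k$, and let $\oout$ consist of the others. These are independent Poisson processes.

\subsection*{The arriving line elements}

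Follow each point of $E(h,k)$ until it first reaches $\partial D_k$, and call $A$ the set of line elements thus obtained. This map is one-to-one, because the starting point is recovered by running the orbit backward until it meets $D_h$. By (F1),
\[
  \mu(A)=J(h,k).
\]
The orbit segments involved lie in $D_k$, so $A$ is determined by $\oin$. By (F3):

\begin{quote}
$(*)$ \ If $x'\in A$, the forward orbit of $Ix'$ reaches $D_h$ before it returns to $\partial D_k$.
\end{quote}

Say that $x\in A$ is \emph{lost} if its forward orbit reaches $D_h$ before $\partial D_{k+\ell}$. The lost elements come from points of $E(h,k)\setminus E(h,k+\ell)$. Hence
\begin{equation}
\label{eq-lost}
  J(h,k)-J(h,k+\ell)\ \ge\ \mu\{x\in A:\ x\text{ is lost}\}.
\end{equation}

\subsection*{Passing the protruding trees}

Some trees of $\oin$ stick out of $D_k$. The point of this step is that they cannot turn the particle back.

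Let $A_F$ be the part of $A$ based on a facet $F$ of $D_k$. After relabeling and reflecting the axes, we may suppose that $F\subset\{q_d=R\}$. Let $H:=\{q_d=R+1\}$.

Follow $x\in A_F$ in the table from which $\oout$ has been removed. Its velocity component $v_d=\theta_d$ can change sign only on the lower $d$-face of a tree. A tree of $\oin$ meets $D_k$, so its lower $d$-face is at height at most $R$. By (A2), no tree of $\B$ meets the strip $R\le q_d\le R+3$. Therefore the orbit rises at a constant rate, and reaches $H$ at time $1/\theta_d$.

Call $g(x)$ the line element in which it reaches $H$. The map $g$ is one-to-one, preserves $\mu$, and is determined by $\oin$. Since all sides are at most $1$, no tree of $\oin$ reaches above $H$.

Partition $H$ into cubes $S$ of side $\eps$. For each $S$, and each $v\in\V$ with $v_d>0$, put
\[
  Y_{F,S,v}:=\{y\in S:\ (y,v)\in g(A_F)\},\qquad
  A_{F,S,v}:=g^{-1}\big(Y_{F,S,v}\times\{v\}\big).
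\]
Do the same on every facet. Up to null sets, the sets $A_{F,S,v}$ partition $A$. At most $Ck^{d-1}$ of them are non-empty, because $g$ moves points by at most $1/\theta_*$.

\subsection*{Placing a corner}

\begin{lemma}
\label{lem-local}
For every triple $(F,S,v)$,
\[
  \E\Big[\,\mu\{x\in A_{F,S,v}:\ x\text{ is lost}\}\ \Big|\ \oin\Big]
  \ \ge\ \kappa_1\,\mu(A_{F,S,v})^2 .
\]
\end{lemma}

\begin{proof}
The law of the random boxes and the corridors in (A2) are both invariant under reflections of the axes. So we may take $F$ as above and $v=\theta$. Write $Y:=Y_{F,S,\theta}$, so that $\mu(A_{F,S,\theta})=\theta_d|Y|$. Condition on $\oin$, which fixes $Y$.

The admissible positions for the apex of the corner are
\[
  \mathcal Z:=\{c=p+\tau\theta:\ p\in S,\ 1<\tau\theta_d<2\}.
\]
In the coordinates $(p,\tau\theta_d)$, Lebesgue measure on $\mathcal Z$ is the product measure. Every $c\in\mathcal Z$ has $R+2<c_d<R+3$.

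Call a box a \emph{$j$-mirror at $c$} if its lower $j$-face lies in $\{q_j=c_j\}$ and contains all the points of this hyperplane within $\ell^\infty$-distance $\delta$ of $c$. In terms of its parameters, this means
\begin{equation}
\label{eq-mirror}
  a_j=c_j,\qquad c_i+\delta-s_i\le a_i\le c_i-\delta\quad(i\ne j).
\end{equation}
Such a box is disjoint from the interior of $O_c$. It contains $c$, so for $c\in\mathcal Z$ it lies strictly above $H$. In particular it does not meet $D_k$.

Let $U$ be the closed $\ell^\infty$-ball of radius $K$ about the center of $S$. It contains $\mathcal Z$. Let $\xi$ be the family of boxes of $\oout$ that meet $U$. This is a Poisson process, independent of $\oin$. Its intensity measure $\Lambda$ has total mass at most $\Lambda_0:=\rho(2K+1)^d$.

\medskip
\emph{Claim.} Suppose that $\xi$ consists of exactly $d$ boxes $B_1,\dots,B_d$, where each $B_j$ is a $j$-mirror at the same point $c=p+\tau\theta\in\mathcal Z$. If $y$ and $y':=2p-y$ both belong to $Y$, then $x:=g^{-1}(y,\theta)$ is lost, null sets aside.

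\medskip
Put $x':=g^{-1}(y',\theta)\in A$. We follow the orbit of $x$ in the true table, in four stages.

\begin{enumerate}
\item The segment from $x$ to $g(x)$ lies in $U$ and below $H$, so it meets no box of $\oout$. The true orbit therefore arrives at $(y,\theta)$.

\item Lemma \ref{lem-corner} applies, since $|y-p|_\infty\le\eps$ and $\tau>1>\eps/\theta_*$. The orbit described there lasts $2\tau\le4/\theta_*$. It stays in $U$, at heights between $R+1$ and $R+3$, where the only trees are $B_1,\dots,B_d$. It touches $\partial O_c$ only within distance $2\eps/\theta_*=\delta$ of $c$, hence on the faces of the mirrors. So it is the true orbit, which thus returns to $H$ as $(y',-\theta)=Ig(x')$.

\item The segment from $x'$ to $g(x')$ also meets no box of $\oout$. By (F3), the orbit runs through this segment backward and arrives at $Ix'$.

\item By $(*)$, it then reaches $D_h$ without leaving $D_k$.
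\end{enumerate}
The first three stages last at most $6/\theta_*<\ell L$ in total, so the orbit does not reach $\partial D_{k+\ell}$. This proves the claim.

\medskip
Let $X$ be the $\mu$-measure of the lost part of $A_{F,S,\theta}$. For $c=p+\tau\theta\in\mathcal Z$, set
\[
  w(c):=\theta_d\,\big|\{y\in Y:\ 2p-y\in Y\}\big| .
\]
Given an ordered $d$-tuple of boxes, let $c_j$ be the $j$-th coordinate of the corner of $B_j$. Define $\Psi(B_1,\dots,B_d):=w(c)$ if $c\in\mathcal Z$ and each $B_j$ is a $j$-mirror at $c$. Define $\Psi:=0$ otherwise. By the claim,
\[
  X\ \ge\ \mathbf 1_{\{\#\xi=d\}}\ \frac1{d!}\sum_{\text{orderings of }\xi}\Psi .
\]
The process $\xi$ has $d$ points with probability $e^{-|\Lambda|}|\Lambda|^d/d!$, and these are then independent with law $\Lambda/|\Lambda|$. Hence
\[
  \E[X\mid\oin]\ \ge\ \frac{e^{-\Lambda_0}}{d!}\int\Psi\,d\Lambda^{\otimes d}.
\]

Every mirror at a point of $\mathcal Z$ meets $U$ and avoids $D_k$. On such boxes, therefore, $\Lambda$ coincides with $\rho\,da\,\nu(ds)$. Fix $c$, which amounts to fixing one parameter of each box. By \eqref{eq-mirror}, the remaining parameters of $B_j$ range over a set of measure at least $\rho\,\delta^{d-1}\nu_j$. Fubini's theorem and Lemma \ref{lem-mid} give
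\[
  \int\Psi\,d\Lambda^{\otimes d}\ \ge\ \prod_{j=1}^d\big(\rho\,\delta^{d-1}\nu_j\big)\int_{\mathcal Z}w(c)\,dc
  \ =\ \prod_{j=1}^d\big(\rho\,\delta^{d-1}\nu_j\big)\ 2^{1-d}\,\theta_d\,|Y|^2 .
\]
Since $\theta_d|Y|^2\ge\mu(A_{F,S,\theta})^2$, the lemma follows.
\end{proof}

\subsection*{Summing over the wall}

\begin{proof}[Proof of Proposition \ref{prop-layer}]
The sets $A_{F,S,v}$ are disjoint, so their lost parts add up. Combine \eqref{eq-lost}, Lemma \ref{lem-local} and the Cauchy--Schwarz inequality:
\[
  \E\big[J(h,k)-J(h,k+\ell)\ \big|\ \oin\big]
  \ \ge\ \kappa_1\sum_{F,S,v}\mu(A_{F,S,v})^2
  \ \ge\ \frac{\kappa_1\,J(h,k)^2}{C\,k^{d-1}} .
\]
Take expectations and apply Jensen's inequality.
\end{proof}

\appendix

\section{Appendix: Examples}
\label{app}

\subsection*{Three models that satisfy (A1)--(A3)}

\emph{The Ehrenfest model.} Take $d=2$, $\B=\emptyset$, $\nu=\delta_{(1,1)}$ and $\theta=(1,1)/\sqrt2$. After a rotation by $\pi/4$, this is the wind-tree model of \cite{ee,hc} with overlapping trees. The density $\rho$ is arbitrary.

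\medskip\noindent
\emph{A continuum mirror model.} Take $d=2$, $\B=\emptyset$ and $\nu=\frac12(\delta_{(1,0)}+\delta_{(0,1)})$. The trees are two-sided horizontal and vertical mirrors of unit length. The corners are formed where two mirrors cross.

\medskip\noindent
\emph{The periodic model with defects.} Let $0<\alpha,\beta<1$ and $L>6/(1-\max\{\alpha,\beta\})$. Let $\B$ consist of the rectangles with sides $\alpha L$ and $\beta L$ centered at the points of $(L/2,L/2)+L\Z^2$. Up to scale, this is the periodic table of \cite{dhl}, and it satisfies (A2). Add Poisson boxes as in (A1), at any density $\rho>0$. In every direction satisfying (A3), the perturbed flow is almost surely recurrent, and its displacement exponent is at most $1/2$.

\subsection*{An ensemble of disjoint trees}

Overlaps are used only to produce corners. We illustrate this with a planar ensemble of independent cells, of the kind considered in \cite{le,sldc}.

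Fix $0<b<a\le1/20$ and $\gamma\in(0,1)$, and consider the cross
\[
  \big([-a,a]\times[-b,b]\big)\cup\big([-b,b]\times[-a,a]\big).
\]
Each unit cell of $\Z^2$ independently contains a translate of this cross with probability $\gamma$, and is empty otherwise. When a cross is present, its center is uniformly distributed over the positions for which it lies inside the cell. Set $L=1$. Constants may now depend on $a$, $b$, $\gamma$ and $\theta$.

\begin{proposition}
Under \emph{(A3)}, the conclusions of Theorems \ref{thm-rec} and \ref{thm-diff} and of Corollary \ref{cor} hold for this ensemble.
\end{proposition}

\begin{proof}
Besides Proposition \ref{prop-layer}, Section \ref{sec-scheme} uses only (F1)--(F3) and translation invariance. So it is enough to prove the analog of Lemma \ref{lem-local}.

Let $\oin$ be the content of the cells in $D_k$. No tree protrudes, so $g$ is the identity and $H$ is the line containing the side $F$ of $D_k$. Partition each side into equal segments $S$, of a fixed length at most $\eps:=(a-b)\theta_*/2$. By symmetry, suppose that $F$ is the top side and $v=\theta$.

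Consider the ray that starts at the midpoint of $S$ in the direction $\theta$, and let $T:=11/\theta_*$. During $[0,T]$ it spends a time at most $\frac25T+1/\theta_*$ in the set $\{\mathrm{dist}(q_i,\Z)<1/5\}$, for each $i=1,2$. Since $\frac45T+2/\theta_*<T$, at some time $\tau_0\in[1/5,T]$ it is at a point $z$ whose distance from the boundary of its cell is at least $1/5$. This cell lies outside $D_k$. Put
\[
  \mathcal Z:=\{p+\tau\theta:\ p\in S,\ |\tau-\tau_0|\le1/20\}.
\]
The points of $\mathcal Z$ are at distance at least $1/10$ from the boundary of the cell of $z$.

If this cell contains a cross, let $c$ be its center minus $(b,b)$. The cross is disjoint from the interior of $O_c$, and it contains the parts of $\partial O_c$ within distance $a-b$ of $c$. The law of $c$ has density at least $\gamma$ on $\mathcal Z$. Independently of $c$ and $\oin$, with probability bounded below, all the other cells outside $D_k$ within distance $2T+2$ of $S$ are empty.

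Suppose that this happens and that $c=p+\tau\theta\in\mathcal Z$. Then $\tau\ge3/20>\eps/\theta_*$ and $2\eps/\theta_*=a-b$. So Lemma \ref{lem-corner} describes the true orbit of $(y,\theta)$ for every $y\in S$. Choose $\ell>2T+1$. By $(*)$, the element $(y,\theta)$ is lost whenever $y$ and $2p-y$ both lie in $Y_{F,S,\theta}$. Integrating over $c\in\mathcal Z$ and applying Lemma \ref{lem-mid} gives the inequality of Lemma \ref{lem-local}.
\end{proof}

\end{document}
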